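\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newcommand{\seq}{\subseteq}
\newcommand{\stm}{\setminus}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kap}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}
\newcommand{\prt}{\partial}

\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\PP}{{\mathbb P}}

\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}

\newtheorem{claim}{Claim}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\title{Quadratic residues are far from difference sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

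\subjclass[2020]{Primary: 11B13; Secondary: 11A15, 11B30, 11P70, 11T06}

\begin{document}
\baselineskip = 16pt

\begin{abstract}
Lev and Sonn asked whether the quadratic residues modulo a prime $p>13$ can
be exactly the non-zero differences of a set $A\seq\F_p$, and Kalmynin proved
that they cannot. We show that this is impossible even approximately: for
every $\eps>0$ and all large $p$, every set $A-A$ differs from the set of
quadratic residues in at least $p^{4/5-\eps}$ elements. Indeed, if $A-A$ has
$p^{1-o(1)}$ elements, then at least $p^{4/5-o(1)}$ of them are non-residues.

The result extends to all large proper subgroups of $\F_p^\times$, and it has
a counterpart, with the same exponent, for S\'ark\"ozy's problem on sumsets.
The proof combines a many-variable form of Stepanov's method with a
combinatorial argument that controls repeated differences.
\end{abstract}

\maketitle

\section{Background and Motivation}\label{s:history}

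Let $\cR_p$ be the set of quadratic residues modulo an odd prime $p$. Lev and
Sonn \cite{b:ls} asked whether the differences of distinct elements of a set
$A\seq\F_p$ can run through $\cR_p$, taking every value once. This happens for
$p=5$ and $p=13$. They found several necessary conditions, and with their help
excluded all $p$ with $13<p<10^{18}$. Their question is a relative of
S\'ark\"ozy's conjecture \cite{b:sa} that $\cR_p$ is not a sum of two sets
with at least two elements each.

Both problems are now solved. Let $H$ be a proper subgroup of $\F_p^\times$.
Hanson and Petridis \cite{b:hp} used Stepanov's method to show that
$A+B\seq H\cup\{0\}$ implies $|A||B|\le|H|+|A\cap(-B)|$. Kalmynin \cite{b:k}
analysed the case of equality. He proved S\'ark\"ozy's conjecture, and showed
that $A-A=H\cup\{0\}$ is possible only for $|H|\in\{2,6\}$. For further work
on exact decompositions see Rudnev and Tyrrell \cite{b:rt}, and Cochrane, Yip,
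and Yoo \cite{b:cyy}. Very recently Cochrane \cite{b:c} passed the
square-root barrier:
\begin{equation}\label{e:cochrane}
  A+B\seq H\cup\{0\}\quad\text{implies}\quad \min\{|A|,|B|\}<10|H|^{2/5}.
\end{equation}

With equality excluded, the next question is a quantitative one.

\smallskip
\begin{quotation}
\emph{How many elements must be added to $\cR_p$, or removed from it, to
obtain a set of the form $A-A$?}
\end{quotation}
\smallskip

Approximate representations $\cR_p\approx A+A$ were considered earlier by
Shkredov \cite{b:sh}. For differences, a first answer can be read off from
\eqref{e:cochrane}. If the symmetric difference $(A-A)\sd H$ has $K\le|H|/2$
elements, then $|A|^2\ge|H|/2$, and a greedy choice gives at least
$|A|/(2K+1)$ elements of $A$ with all their differences in $H\cup\{0\}$. Hence
$K\gg|H|^{1/10}$. In this paper we obtain the exponent $4/5-\eps$.

There are two difficulties. First, $A$ may have only about $\sqrt{p/2}$
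elements, and then the classical character sum estimates do not show that any
of its differences is a non-residue. Second, even if many pairs of elements of
$A$ differ by a non-residue, these differences may take few values, while the
remaining pairs cover $\cR_p$ without repetitions.

\section{Summary of Results}\label{s:summary}

Throughout, $p$ is a prime and $H$ is a proper subgroup of $\F_p^\times$ of
order $t$; in particular, $2t<p$. Our principal result is the following.

\begin{theorem}\label{t:diff}
For every $\eps>0$, if $t$ is sufficiently large in terms of $\eps$, then
  $$ |(A-A)\sd H| \ge t^{4/5-\eps} $$
for every set $A\seq\F_p$.
\end{theorem}

In fact, we may discard almost all of $H$, and it is still necessary to add
many new elements. This remains true for sumsets.

\begin{theorem}\label{t:sum}
Let $0<\eta<1/10$, and let $t$ be sufficiently large in terms of $\eta$. If
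$A,B\seq\F_p$ satisfy $\min\{|A|,|B|\}\ge t^\eta$ and $|A+B|\ge t^{1-\eta}$,
then
  $$ |(A+B)\stm gH| \ge t^{4/5-8\eta} $$
for every $g\in\F_p^\times$.
\end{theorem}

Theorem~\ref{t:diff} follows at once. If $|A-A|<t/2$, then half of $H$ is
missing from $A-A$. Otherwise $|A|\ge\sqrt{t/2}$, and Theorem~\ref{t:sum}
applies with $B=-A$ and $\eta$ as small as we please. Taking $gH$ to be each
of the two cosets of $\cR_p$, we get in the same way

\begin{corollary}\label{c:both}
Let $0<\eta<1/10$, and let $p$ be sufficiently large in terms of $\eta$. If
$A\seq\F_p$ and $|A-A|\ge p^{1-\eta}$, then $A-A$ contains at least
$p^{4/5-9\eta}$ quadratic residues and at least $p^{4/5-9\eta}$ quadratic
non-residues.
\end{corollary}

The example $A=H$, $B=\{0\}$ shows that Theorem~\ref{t:sum} needs some lower
bound on the sizes of the summands. For the distance to $\cR_p$, it is enough
to exclude singletons.

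\begin{corollary}\label{c:sarkozy}
For every $\eps>0$ and all sufficiently large primes $p$, any sets
$A,B\seq\F_p$ with $\min\{|A|,|B|\}\ge2$ satisfy
$|(A+B)\sd\cR_p|\ge p^{4/5-\eps}$.
\end{corollary}

For the deduction we use Weil's bound \cite[Theorem~5.41]{b:ln}: if $\chi$ is
the quadratic character and $F\in\F_p[x]$ is monic and not a square, then
$|\sum_x\chi(F(x))|\le(\deg F-1)\sqrt p$. Suppose that
$K:=|(A+B)\sd\cR_p|<p^{4/5-\eps}$ and $2\le k:=|B|\le|A|$.
Theorem~\ref{t:sum}, with $\eta$ small, shows that $k<p^{1/20}$. Let
$A':=\{a\in A\colon a+B\seq\cR_p\}$. Then $|A\stm A'|\le kK$, so that
\begin{equation}\label{e:almostall}
  |\cR_p\stm(A'+B)| \le (k^2+1)K = o(p).
\end{equation}
In particular, $|A'|\ge p/(3k)\ge6\sqrt p$. On the other hand,
  $$ |A'|k^4 \le \sum_{x\in\F_p}\Big(\sum_{b\in B}\chi(x+b)\Big)^4
                                               \le 3k^2p+3k^4\sqrt p. $$
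Hence $|A'|k^2\le6p$, and $k\le18$. Since $k$ is bounded, Weil's bound now
gives $2^{-|B-B|}p+O(\sqrt p)$ residues $x$ such that $x+d$ is a non-residue
for every non-zero $d\in B-B$. None of them lies in $A'+B$, which contradicts
\eqref{e:almostall}.

The first of the two difficulties named in Section~\ref{s:history} is handled
by an auxiliary estimate, in which sums are counted with multiplicities.

\begin{proposition}\label{p:pairs}
Let $0<\eta<1$, let $t$ be sufficiently large in terms of $\eta$, and write
$T:=t^\eta$. If $U,V\seq\F_p$ satisfy
  $$ \min\{|U|,|V|\}\ge T \quad\text{and}\quad
                                     |U||V|\max\{|U|,|V|\}\ge tT^2, $$
then $a+b\notin H$ for at least $|U||V|/T$ pairs $(a,b)\in U\times V$.
\end{proposition}

The proof builds on Cochrane's proof of \eqref{e:cochrane}, which works on a
two-dimensional grid. From \cite{b:c} we take the Taylor congruence, the
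polynomial multipliers and the differential identity that makes them
economical, the passage to a relation of low degree, and the use of a
Wronskian bound of Guruswami and Kopparty \cite{b:gk}. We add an induction on
the dimension of the grid. We also replace Cochrane's auxiliary polynomial by
a determinant, so that the multipliers can cancel exceptional pairs, as error
locators do in the Berlekamp--Welch decoder.

To state the result of the induction, let $\K:=\F_p(z)$ and
$\prt:=\prt/\prt z$, and for further indeterminates $v_0,v_1,\dots$ put
  $$ \Pi_m:=(z+v_0)\cdots(z+v_m),\qquad f_m:=\Pi_m^{-t}. $$
Given $V\seq\F_p$, the \emph{restriction} of an element of
$\K[v_0,\dots,v_m,\Pi_m^{-1}]$ to the grid $V^{m+1}$ is the vector of its
values at the points $(v_0,\dots,v_m)\in V^{m+1}$. The entries of this vector
lie in $\K$, and restriction commutes with $\prt$.

\begin{lemma}\label{l:grid}
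For every integer $m\ge0$ there is $c_m>0$ with the following property. Let
$V\seq\F_p$ have $\beta\le t$ elements, and let $D$ and $R$ be positive
integers with
  $$ D\le c_m\beta,\qquad R\le c_m\min\{t,\,\beta(\beta/D)^m\}. $$
Then the restrictions to $V^{m+1}$ of the $RD^m$ functions
  $$ v_1^{i_1}\cdots v_m^{i_m}\,\prt^rf_m,
                           \qquad 0\le i_1,\dots,i_m<D,\quad 0\le r<R, $$
are linearly independent over $\K$.
\end{lemma}

The second difficulty is combinatorial, and it is here that the exponent $4/5$
arises. Suppose that many pairs have their sums in a small set. Such a pair can
be exchanged for many others with the same sum. We perform two exchanges in a
sum of three terms, and show that they produce more outcomes than there is
room for. The counting is in the tradition of Ruzsa's triangle inequality and
of Katz and Tao \cite{b:kt}. The expectation that successive exchanges
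contribute independently comes from Zak's superadditivity of secant defects
\cite{b:z}. No result from these sources is needed.

The statement one would most like to have is $|(A-A)\sd\cR_p|\gg p$, and we
have not been able to prove it. Proposition~\ref{p:pairs} gives $p^{1-o(1)}$
if every non-zero difference has $p^{o(1)}$ representations, so the loss in
the exponent is due entirely to repeated differences.

Lemma~\ref{l:grid} is proved in Section~\ref{s:grid}, and
Proposition~\ref{p:pairs} in Section~\ref{s:pairs}. The proof of
Theorem~\ref{t:sum} occupies Sections~\ref{s:shifts} and~\ref{s:exchange}; it
uses the earlier sections only through the statement of
Proposition~\ref{p:pairs}.

\section{Independence on a Grid: the Proof of Lemma~\ref{l:grid}}
\label{s:grid}

We begin with two facts that are also used in the next section. By induction
on $r$,
\begin{equation}\label{e:degree}
  \Pi_m^{t+J}\prt^rf_m \ \text{is a polynomial of degree at most $(m+1)J$
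     in $z$},\qquad 0\le r\le J.
\end{equation}
Next, if $g\in\K$ has no pole at $c\in\F_p$, and $1\le J\le p$, then
\begin{equation}\label{e:taylor}
  g(c)\equiv\sum_{r<J}\frac{(c-z)^r}{r!}\,\prt^rg \pmod{(z-c)^J}.
\end{equation}
It suffices to check this for the powers of $z-c$, where it is the binomial
theorem.

We prove the lemma by induction on $m$. For $m=0$ we take $c_0=1$. In this case
  $$ \prt^rf_0=(-1)^r\,t(t+1)\cdots(t+r-1)\,(z+v_0)^{-t-r}, $$
the numerical factor is non-zero for $r<R\le\beta\le t$, and the assertion
follows from the non-vanishing of the Vandermonde determinant.

Let now $m\ge1$, and let $c_m$ be sufficiently small in terms of $m$ and
$c_{m-1}$. Notice that $\beta\ge1/c_m$ is then large. By a \emph{relation} we
mean a formal differential operator $\cL=\sum_r q_r\prt^r$, with
$q_r\in\K[v_1,\dots,v_m]$, such that $\cL f_m$ restricts to zero on $V^{m+1}$.
Suppose that there is a non-zero relation of order less than $R$ and of degree
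less than $D$ in each $v_j$.

\subsection*{A relation of small degree in $z$}
Multiply this relation on the left by the operators
$v_1^{i_1}\cdots v_m^{i_m}\prt^l$ with $i_j<D$ and $l<R$. The ring of formal
differential operators has no zero divisors, so we get $RD^m$ linearly
independent relations of order less than $2R$ and of degree less than $2D$ in
each $v_j$. The relations of this shape are the solutions of a linear system
over $\K$ in $k:=2^{m+1}RD^m$ unknowns. Thus the system has rank at most
$(1-2^{-m-1})k$, and by \eqref{e:degree} its coefficients can be taken to be
polynomials of degree at most $2(m+1)R$.

Put $d:=2^{m+2}(m+1)R$, and look for a solution in polynomials of degree less
than $d$. This is a system over $\F_p$ with $kd$ unknowns and at most
  $$ (1-2^{-m-1})k\,(d+2(m+1)R)=(1-4^{-m-1})kd $$
independent equations. Hence there is a relation
  $$ \cL=\sum_{r\le\rho}q_r\prt^r,\qquad q_r\in\F_p[z,v_1,\dots,v_m],
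                                       \quad q_\rho\ne0,\quad \rho<2R, $$
whose coefficients have degree less than $d$ in $z$ and less than $2D$ in each
$v_j$.

Split $V$ into disjoint parts $V_1$ and $V_2$, each of size at least
$\beta/3$, and set
\begin{equation}\label{e:n}
  n:=\lceil 16Dd/\beta\rceil+4D.
\end{equation}
We have $n\ll_m DR/\beta+D\le 2c_m\min\{t,\beta(\beta/D)^{m-1}\}$. Therefore,
if $c_m$ is small enough, the induction hypothesis applies to the set $V_1$
with $4D$ and $4n$ in place of $D$ and $R$; moreover, $4n$, $2R$, and $d$ are
all at most $t$.

\subsection*{The leading coefficient has zeros of high order}
Call $b\in V_2$ \emph{irregular} if the polynomial
$q_\rho(z,v_1,\dots,v_{m-1},b)$ is not divisible by $(z+b)^n$.

\begin{claim}\label{m:irregular}
At most $m2^{m+2}$ elements of $V_2$ are irregular.
\end{claim}

\begin{proof}
Consider the matrix whose rows are the restrictions to $V_1^m$ of
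\begin{equation}\label{e:rows}
  \Pi_{m-1}^{t+4n}\,v_1^{i_1}\cdots v_{m-1}^{i_{m-1}}\,\prt^lf_{m-1},
                                    \qquad 0\le i_j<4D,\quad 0\le l<4n.
\end{equation}
By the induction hypothesis the rows are independent. Fix a non-zero maximal
minor $W\in\F_p[z]$. By \eqref{e:degree},
$\deg W\le16mn^2(4D)^{m-1}$. It thus suffices to show that, for every
irregular $b$, the minor $W$ vanishes at $-b$ to order at least
$2n^2(2D)^{m-1}$.

Fix such an element $b$, put $v_m=b$ and $\xi:=z+b$, and expand
  $$ \xi^{\rho-r}q_r=\sum_{j\ge\rho-r}q_{r,j}\,\xi^j,
                               \qquad q_{r,j}\in\F_p[v_1,\dots,v_{m-1}], $$
letting $q_{r,j}:=0$ for $j<\rho-r$. With $(x)_r:=x(x-1)\cdots(x-r+1)$, define
  $$ I_j(x):=\sum_{r\le\rho}q_{r,j}\,(x-t)_r. $$
Let $h$ be the least index with $I_h\ne0$. Since $b$ is irregular, $h<n$. The
polynomial $I_h(x)$ is the product of $(x-t)_{\max\{\rho-h,0\}}$ and a
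polynomial of degree at most $h$ in $x$. The first factor does not vanish at
any integer $0\le s<2n$, as it is then a product of integers lying strictly
between $-p$ and $0$. Consequently, for at least $n$ integers $s\in[0,2n)$,
the value $I_h(s)$ is a non-zero polynomial in $v_1,\dots,v_{m-1}$.

At any point of $V_1^m$, the function $f_{m-1}$ has no pole at $z=-b$. If
$\sum_lg_l\xi^l$ is its power series, then at that point
  $$ 0=\xi^{t+\rho}\,\cL\big(\xi^{-t}f_{m-1}\big)
                                  =\sum_{j,l}I_j(l)\,g_l\,\xi^{j+l}. $$
Taking the coefficient of $\xi^{h+s}$, we see that the restriction to $V_1^m$
of the function
  $$ \sum_{l\le s}\frac{I_{h+s-l}(l)}{l!}\,\prt^lf_{m-1} $$
vanishes at $z=-b$. Take these functions for $n$ values of $s<2n$ with
$I_h(s)\ne0$, and multiply them by all monomials in $v_1,\dots,v_{m-1}$ of
degree less than $2D$ in each variable. We obtain $n(2D)^{m-1}$ functions
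$\Psi$, each of which is an $\F_p$-linear combination of the functions
$v_1^{i_1}\cdots v_{m-1}^{i_{m-1}}\prt^lf_{m-1}$ with $i_j<4D$ and $l<2n$.
Looking at the highest derivative present, we see that their coefficient
vectors are linearly independent.

By \eqref{e:taylor}, for each of these $\Psi$ the restriction of
  $$ \Pi_{m-1}^{t+4n}\sum_{r<2n}\frac{(-\xi)^r}{r!}\,\prt^r\Psi $$
is divisible by $\xi^{2n}$. This restriction is a combination of the rows
\eqref{e:rows} with coefficients in $\F_p[z]$, and at $z=-b$ these
coefficients reduce to those of $\Psi$. So we can multiply our matrix on the
left by a polynomial matrix, invertible at $z=-b$, in such a way that
$n(2D)^{m-1}$ rows become divisible by $\xi^{2n}$. This gives the required
order of vanishing.
\end{proof}

\subsection*{A Wronskian}
Regard $q_\rho$ as a polynomial in $v_1,\dots,v_{m-1}$, and let $Q(z,v_m)$ be
one of its non-zero coefficients. There are fewer than $2D$ elements $b$ with
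$Q(z,b)=0$. By Claim~\ref{m:irregular}, for at least
$\beta/3-m2^{m+2}-2D\ge\beta/4$ elements $b\in V_2$, the polynomial $Q(z,b)$
is non-zero and divisible by $(z+b)^n$.

All these polynomials lie in the span of the coefficients of $Q$ with respect
to $v_m$. This space has dimension at most $2D$, and it has a basis of
polynomials of pairwise distinct degrees, all less than $d<p$. The Wronskian
of this basis has degree at most $2Dd$. It is non-zero, since its leading
coefficient is a non-zero multiple of the Vandermonde determinant of the
degrees. Passing to a basis that contains $Q(z,b)$, we see that the Wronskian
vanishes at $-b$ to order at least $n-2D\ge n/2$. Thus $\beta n/8\le2Dd$,
contrary to \eqref{e:n}. Lemma~\ref{l:grid} is proved.

\section{Many Pairs Leave the Subgroup: the Proof of
  Proposition~\ref{p:pairs}}\label{s:pairs}

We first show that, once multipliers in all the variables are allowed, each
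new derivative of $f_m$ adds little. For $m=1$ this is the key observation of
\cite[Section~3.2]{b:c}.

\begin{lemma}\label{l:span}
For positive integers $D_0,\dots,D_m$ and $R$, the functions
$v_0^{i_0}\cdots v_m^{i_m}\prt^rf_m$ with $0\le i_j<D_j$ and $0\le r<R$ span
over $\K$ a space of dimension at most
  $$ \prod_jD_j+R\Big(\prod_jD_j-\prod_j(D_j-1)\Big). $$
\end{lemma}

\begin{proof}
Let $r\ge1$, and differentiate $r-1$ times the identity
$\Pi_m\prt f_m=-t(\prt\Pi_m)f_m$. This expresses $\Pi_m\prt^rf_m$ through the
lower derivatives of $f_m$, with coefficients of degree at most $1$ in each
$v_j$. Hence, if $q\in\K[v_0,\dots,v_m]$ has degree less than $D_j-1$ in each
$v_j$, then $q\Pi_m\prt^rf_m$ lies in the span of the listed functions of
order less than $r$. The functions of order $r$ therefore raise the dimension
by at most $\prod_jD_j-\prod_j(D_j-1)$.
\end{proof}

Suppose that Proposition~\ref{p:pairs} fails for the sets $U$ and $V$. By
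symmetry we may assume that $|U|^2|V|\ge tT^2$. We may also assume that
$\beta:=|V|\le t$. Indeed, if $V$ is larger, we keep the $t$ elements
$b\in V$ with the fewest sums $a+b\notin H$; the assumptions survive since
$|U|\ge T$. Put
  $$ m:=\lceil2/\eta\rceil,\qquad e:=\lceil4\beta/T\rceil,
                                   \qquad J:=\lceil\sqrt{te}\,\rceil. $$
Then $e\le5\beta/T$ and $e\le J\le3t/\sqrt T$. At least half of the elements
$a\in U$ are \emph{good}, in the sense that $a+b\notin H$ for at most $e/2$
elements $b\in V$.

Write $\Pi:=\Pi_m$ and $f:=f_m$. Call a polynomial in $v_0,\dots,v_m$
\emph{small} if its degree in each $v_j$ is less than $e$. Let $\cP$ be the
$\K$-span of the restrictions to $V^{m+1}$ of the small monomials; since
$e\le\beta$, it has dimension $e^{m+1}$. Let $\cW$ be the $\K$-span of the
restrictions of the functions $q\,\prt^rf$, with $q$ a small monomial and
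$r<J$. By Lemma~\ref{l:span},
\begin{equation}\label{e:dimW}
  \dim\cW\le e^{m+1}+(m+1)Je^m.
\end{equation}

\begin{claim}\label{m:disjoint}
We have $\cP\cap\cW=\{0\}$.
\end{claim}

\begin{proof}
Suppose that $\Psi=\sum_{r<J}q_r\prt^rf$, with small polynomials $q_r$ over
$\K$, restricts to a non-zero element of $\cP$. As a rational function of
$v_0$, the function $\Psi$ is non-zero, vanishes at infinity, and has no poles
other than $v_0=-z$. So it has a pole along $z+v_0=0$, of some order $\nu$
with $1\le\nu<t+J$. Put $D:=8me$ and $R:=8J$. Since $t+R<p$, the derivative
$\prt^l\Psi$ has a pole of order exactly $\nu+l$ for every $l<R-J$.
Consequently, the functions
  $$ v_1^{i_1}\cdots v_m^{i_m}\,\prt^l\Psi,
                              \qquad 0\le i_j<D-e,\quad 0\le l<R-J, $$
are linearly independent over $\K$. Their span $\cY$ has dimension
$(D-e)^m(R-J)\ge\frac{49}{64}RD^m$.

The space $\cY$ is contained in the space $\cX$ described in
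Lemma~\ref{l:span} with $D_0=e$ and $D_1=\dots=D_m=D$, and
  $$ \dim\cX\le eD^m+R(D^m+meD^{m-1})\le\tfrac54RD^m. $$
Since $\cP$ is closed under $\prt$, the restriction of $\cY$ lies in the span
of the restrictions of $eD^m\le\frac18RD^m$ monomials. The restriction of
$\cX$ therefore has dimension at most
  $$ \big(\tfrac54-\tfrac{49}{64}+\tfrac18\big)RD^m<RD^m. $$
This contradicts Lemma~\ref{l:grid}. The assumptions of that lemma hold for
large $t$, because $\beta/D\ge T/(40m)$, $T^m\ge t^2$, and
$R\le24t/\sqrt T$.
\end{proof}

Let $\cM$ be the $\F_p[z]$-module generated by the restrictions of the
functions $\Pi^{t+J}q\,\prt^rf$, with $q$ a small monomial and $r<J$. By
\eqref{e:degree} these restrictions are vectors of polynomials, so $\cM$ is
free, of rank $\dim\cW$. Form a matrix whose rows are a basis of $\cM$,
followed by the restrictions of $\Pi^{t+J}q$ for all small monomials $q$. By
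Claim~\ref{m:disjoint} the rows are independent. Fix a non-zero maximal minor
$W\in\F_p[z]$.

If the basis of $\cM$ is replaced by $\dim\cW$ independent generators from the
list above, then $W$ is multiplied by a non-zero polynomial. Thus
\eqref{e:degree} gives
\begin{equation}\label{e:degW}
  \deg W\le(m+1)J\dim\cW+(m+1)(t+J)e^{m+1}.
\end{equation}

Let $a\in U$ be good, and let $\Lambda(v)$ be the product of $v-b$ over all
$b\in V$ with $a+b\notin H$. The small polynomials $q$ over $\F_p$ that are
divisible by $\Lambda(v_0)\cdots\Lambda(v_m)$ form a space of dimension at
least $(e/2)^{m+1}$. For every such $q$, at every point of $V^{m+1}$ we have
  $$ \Pi^{t+J}q\equiv\sum_{r<J}\frac{(a-z)^r}{r!}\,\Pi^{t+J}q\,\prt^rf
                                                    \pmod{(z-a)^J}. $$
Indeed, either $q$ vanishes at the point, or all the sums $a+v_j$ lie in $H$.
In the latter case $f$ takes the value $1$ at $z=a$, and \eqref{e:taylor}
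applies. The right-hand side restricts to an element of $\cM$. Hence row
operations, which change $W$ only by a non-zero constant factor, make at least
$(e/2)^{m+1}$ rows divisible by $(z-a)^J$. It follows that
  $$ \deg W\ge\tfrac12|U|\,J\,(e/2)^{m+1}. $$
Together with \eqref{e:dimW} and \eqref{e:degW}, this yields
  $$ |U|\ll_m 1+\frac Je+\frac tJ\ll\sqrt{t/e}\ll\sqrt{tT/\beta}. $$
For large $t$ this contradicts $|U|^2\beta\ge tT^2$, and
Proposition~\ref{p:pairs} follows.

\section{Shifts are Rare: Preparations for the Proof of Theorem~\ref{t:sum}}
\label{s:shifts}

Dilating $A$ and $B$, we may assume that $g=1$. Write
  $$ T:=t^\eta,\qquad N:=t/T^2,\qquad E:=(A+B)\stm H,\qquad \kap:=|E|/t. $$
In this section and the next one, $t$ is large and we suppose that the theorem
fails; that is,
\begin{equation}\label{e:contra}
  \kap^5t<T^{-40}.
\end{equation}
Since $(|A||B|)^{3/2}\ge(t/T)^{3/2}\ge tT^2$, Proposition~\ref{p:pairs} shows
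that at least $|A||B|/T$ pairs in $A\times B$ have their sum in $E$. No sum
occurs more than $\min\{|A|,|B|\}$ times, whence
\begin{equation}\label{e:ABsmall}
  \max\{|A|,|B|\}\le T\kap t\le t.
\end{equation}

For every element of $A+B$ choose one representation $a+b$. The chosen pairs
form a bipartite graph $\Gamma$ with parts $A$ and $B$, which has at least
$t/T$ edges, all with distinct sums. Put $\theta:=\eta/4$, and choose non-empty
sets $X\seq A$ and $Y\seq B$ maximizing
  $$ |\Gamma\cap(X\times Y)|\,(|X||Y|)^{-\theta}. $$
Replace $\Gamma$ by $\Gamma\cap(X\times Y)$, and denote by $\Gamma(x)$ the
neighbourhood of a vertex $x$ in this graph. Comparison with the pair $(A,B)$
gives $|\Gamma|\ge tT^{-3/2}$. Comparison with $(X\stm\{x\},Y)$, and the
inequality $(1-u)^\theta\le1-\theta u$, give
$|\Gamma(x)|\ge\theta|\Gamma|/|X|$; for $|X|=1$ this bound is trivial. The
same applies to $Y$. Therefore
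\begin{equation}\label{e:degrees}
  |\Gamma(x)|\ge N/|X|\quad(x\in X),\qquad |\Gamma(y)|\ge N/|Y|\quad(y\in Y).
\end{equation}
Interchanging $A$ and $B$ if necessary, we assume that $|X|\ge|Y|$. By
\eqref{e:contra}--\eqref{e:degrees},
  $$ |X||Y|\ge N \qquad\text{and}\qquad |Y|\ge N/|X|\ge1/(T^3\kap)\ge T. $$
As $|X|^2|Y|\ge N^{3/2}\ge tT^2$, Proposition~\ref{p:pairs} gives
\begin{equation}\label{e:dense}
  |\{(x,y)\in X\times Y\colon x+y\in E\}|\ge|X||Y|/T.
\end{equation}

If $U$ is a subset of one of the parts $X$ and $Y$, we say that an element $v$
of the other part is \emph{$U$-poor} if $u+v\in E$ for fewer than $|U|/T$
elements $u\in U$. Applying Proposition~\ref{p:pairs} to $U$ and the set of
all $U$-poor elements, we get

\begin{lemma}\label{l:poor}
If $|U|\ge T$, $L\ge T$, and $|U|L\max\{|U|,L\}\ge tT^2$, then there are fewer
than $L$ elements that are $U$-poor.
\end{lemma}

Let $Z$ be either of the parts $X$ and $Y$. Call a real number $L\ge T$
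\emph{admissible for $Z$} if $\Delta L\max\{\Delta,L\}\ge tT^2$, where
$\Delta:=N/|Z|$. A direct check shows that
\begin{equation}\label{e:admissible}
\begin{gathered}
  T^6|X||Y|/t\ \text{is admissible for $Y$},\qquad
  T^2|X|^{1/2}\ \text{is admissible for $X$},\\
  T^6|X|^2/t\ \text{is admissible for both $X$ and $Y$}.
\end{gathered}
\end{equation}
Write $r_Z(d):=|Z\cap(Z-d)|$, and call $d\in\F_p$ \emph{$Z$-heavy} if
$r_Z(d)>2T^3\kap|Z|$. The next lemma says that, from any given set of shifts,
only a proportion of about $\kap$ can keep a typical element of $Z$ inside
$Z$. As usual, $u_+:=\max\{u,0\}$.

\begin{lemma}\label{l:shifts}
If $L$ is admissible for $Z$, then for every set $\cD\seq\F_p$ we have
\begin{equation}\label{e:shifts}
  \sum_{v\in Z}\big(|(v+\cD)\cap Z|-L\big)_+\le T^3\kap|\cD||Z|.
\end{equation}
Moreover,
\begin{equation}\label{e:heavy}
  \sum_{d\ \text{is $Z$-heavy}}r_Z(d)\le2L|Z|.
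\end{equation}
\end{lemma}

\begin{proof}
Count the triples $(v,u,d)$ with $v\in Z$, $u\in\Gamma(v)$, $d\in\cD$, and
$v+u+d\in E$. The pair $(v+u+d,d)$ determines $v+u$, and hence the whole
triple. So there are at most $\kap t|\cD|$ triples. On the other hand, by
\eqref{e:degrees} and Lemma~\ref{l:poor}, fewer than $L$ elements of
$(v+\cD)\cap Z$ are $\Gamma(v)$-poor, and each of the others gives at least
$N/(T|Z|)$ triples. This proves \eqref{e:shifts}.

Now let $\cD$ be the set of all $Z$-heavy elements, and denote the sum in
\eqref{e:heavy} by $S$. Then
  $$ S=\sum_{v\in Z}|(v+\cD)\cap Z|\le L|Z|+T^3\kap|\cD||Z|\le L|Z|+S/2, $$
and \eqref{e:heavy} follows.
\end{proof}

As a first application we improve \eqref{e:ABsmall}.

\begin{lemma}\label{l:Xsmall}
We have $|X|\le T^6\kap^2t$.
\end{lemma}

\begin{proof}
By \eqref{e:dense} and the Cauchy--Schwarz inequality, the number of solutions
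of $x+y=x'+y'$ with $x,x'\in X$ and $y,y'\in Y$ is
  $$ \sum_d r_X(d)r_Y(d)\ge Q:=\frac{|X|^2|Y|^2}{T^2\kap t}. $$
We use \eqref{e:heavy} with the first two values in \eqref{e:admissible}. The
$Y$-heavy elements $d$ contribute to this sum at most
  $$ |X|\cdot 2T^6|X||Y|^2/t=2T^8\kap Q\le Q/4. $$
The elements that are $X$-heavy but not $Y$-heavy contribute at most
  $$ 2T^2|X|^{3/2}\cdot2T^3\kap|Y|\le4T^9\kap^2|X|^{1/2}Q
                                 \le4T^{10}(\kap^5t)^{1/2}Q\le Q/4; $$
here we used $|X||Y|\ge N$, \eqref{e:ABsmall}, and \eqref{e:contra}. The
remaining elements are not $X$-heavy, and contribute at most
$2T^3\kap|X||Y|^2$. This quantity is therefore at least $Q/2$, and so
$|X|\le4T^5\kap^2t$.
\end{proof}

\section{Two Exchanges: the Proof of Theorem~\ref{t:sum}}\label{s:exchange}

We keep the notation of Section~\ref{s:shifts}, and fix $L:=T^6|X|^2/t$, which
is admissible for both parts. By Lemma~\ref{l:Xsmall} and \eqref{e:contra},
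\begin{equation}\label{e:L}
  L\le T^{12}\kap^2|X|\le T^{18}\kap^4t<T^{-22}/\kap.
\end{equation}

Choose $x\in X$ uniformly at random, then $y\in\Gamma(x)$ uniformly, and then
$w\in Y$ uniformly and independently of $x$ and $y$. We shall rewrite their
sum twice:
  $$ \sig:=x+y+w=x_1+y+w_1=x_2+y_2+w_1. $$
With substantial probability $x_2+w_1$ will lie in $E$, so that $y_2$ will lie
in the set
  $$ Y_\sig:=\{v\in Y\colon\sig-v\in E\}. $$
We then show that $Y_\sig$ is too small for this to happen.

\subsection*{The first exchange}
Choose $(x_1,w_1)$ uniformly among the pairs in $X\times Y$ with
$x_1+w_1=x+w$. Then $(x_1,w_1)$ is uniformly distributed on $X\times Y$. Given
$x$, the variable $y$ is independent of $(w,x_1,w_1)$. By \eqref{e:degrees},
for all $a,b,c$ we therefore have
\begin{equation}\label{e:flat}
  \PP(x_1=a,\ y=b,\ w_1=c)\le\frac1{N|Y|}.
\end{equation}

Call an element of $E$ \emph{popular} if it is the sum of at least
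  $$ M:=\frac{|X||Y|}{T^2\kap t} $$
pairs in $X\times Y$. By \eqref{e:dense}, the sum $x+w$ is popular with
probability at least $T^{-1}-T^{-2}\ge1/(2T)$. By \eqref{e:L} we have
$M\ge1/(T^4\kap)\ge2L$. So if $x+w$ is popular, then by Lemma~\ref{l:poor} at
least half of the possible values of $x_1$ are not $\Gamma(x)$-poor. Hence the
event
  $$ \Omega_0:=\{x+w\ \text{is popular, and}\ x_1+y\in E\} $$
has probability at least $1/(4T^2)$.

\subsection*{The second exchange}
The pair $(x_1,y)$ need not be uniformly distributed, so we first pass to a
set on which it nearly is. Let $\pi(a,b):=\PP(x_1=a,\,y=b)$. By \eqref{e:flat}
we have $\pi(a,b)\le1/N$, and the pairs with $\pi(a,b)\le1/(T^3|X||Y|)$ have
total probability at most $T^{-3}$. The other pairs fall into $O(\log t)$
dyadic classes. Thus there is $\lam$ with
\begin{equation}\label{e:lam}
  \frac1{T^3|X||Y|}\le\lam\le\frac1N
\end{equation}
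such that, with probability at least $2T^{-3}$, the event $\Omega_0$ occurs
and $\lam<\pi(x_1,y)\le2\lam$. For $s\in E$ let
  $$ X_s:=\{a\in X\colon s-a\in Y,\ \lam<\pi(a,s-a)\le2\lam\}, $$
and put
  $$ \mu:=\frac1{2T^3\kap t\lam}\ge\frac1{2T^5\kap}\ge T. $$
Let $G$ be the set of all pairs $(a,s-a)$ with $s\in E$, $a\in X_s$, and
$|X_s|\ge\mu$. The pairs excluded by the last condition have total probability
at most $|E|\cdot\mu\cdot2\lam=T^{-3}$. Hence the event
  $$ \Omega_1:=\Omega_0\cap\{(x_1,y)\in G\} $$
has probability at least $T^{-3}$. In particular, $G$ is non-empty and
$\mu\le|X|\le t$.

Whenever $(x_1,y)\in G$, choose $x_2$ uniformly in $X_s$, where $s:=x_1+y$,
and put $y_2:=s-x_2\in Y$. This choice depends on the previous ones only
through $(x_1,y)$. So by \eqref{e:flat}, when $(x_1,y)\in G$ we have
\begin{equation}\label{e:w1}
  \PP(w_1=c\mid x_1,y,x_2)=\PP(w_1=c\mid x_1,y)\le\frac1{N|Y|\lam},
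                                                           \qquad c\in Y.
\end{equation}

If $|X_s|\ge\mu$, then by Lemma~\ref{l:poor} fewer than $T\sqrt{t/\mu}$
elements of $Y$ are $X_s$-poor. Let $\delta$ be the probability that
$(x_1,y)\in G$ and $w_1$ is $X_s$-poor. Using in turn \eqref{e:w1},
\eqref{e:lam}, the bound $|Y|\ge N/|X|$, and Lemma~\ref{l:Xsmall}, we get
  $$ \delta^2\le\frac{T^2t}{\mu N^2|Y|^2\lam^2}=\frac{2T^9\kap}{|Y|^2\lam}
       \le\frac{2T^{12}\kap|X|}{|Y|}\le\frac{2T^{14}\kap|X|^2}t
                                                   \le2T^{26}\kap^5t. $$
By \eqref{e:contra}, $\delta\le T^{-3}/2$. If $w_1$ is not $X_s$-poor, then
$x_2+w_1\in E$ with conditional probability at least $1/T$. Therefore the
event
  $$ \Omega_2:=\Omega_1\cap\{x_2+w_1\in E\} $$
has probability at least $T^{-4}/2$. On this event $y_2\in Y_\sig$.

\subsection*{Discarding atypical outcomes}
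We remove from $\Omega_2$ three events, each of probability at most $T^{-5}$.

First, the edges of $\Gamma$ have distinct sums, so by \eqref{e:degrees} the
sum $x+y$ takes no value with probability exceeding $1/N$. As $w$ is
independent of $x+y$, the same is true of $\sig$. The expectation of
$|Y_\sig|$ is thus at most $|E||Y|/N=T^2\kap|Y|$. By Markov's inequality,
\begin{equation}\label{e:Ysig}
  |Y_\sig|\le T^7\kap|Y|
\end{equation}
except with probability at most $T^{-5}$.

Second, the pair $(x_1,x_2)$ takes each value with probability at most
$1/(|X|\mu)$. By \eqref{e:heavy} and \eqref{e:L}, the probability that $x_2$
is defined and $x_2-x_1$ is $X$-heavy is at most $2L/\mu<4T^{-17}\le T^{-5}$.

Third, condition on values of $x_1$, $y$, and $x_2$ such that $x_2-x_1$ is not
$X$-heavy. The set $\cD:=\{d\colon x_1-d\in X,\ x_2-d\in X\}$ then has at most
$2T^3\kap|X|$ elements. By \eqref{e:shifts} and \eqref{e:w1}, the conditional
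expectation of $(|(w_1+\cD)\cap Y|-L)_+$ is at most $2T^6\kap^2|X|/(N\lam)$.
We apply Markov's inequality again, and recall that $L\le T^{12}\kap^2|X|$ and
$N\lam\le1$. Except with probability at most $T^{-5}$, we obtain
\begin{equation}\label{e:rigid}
  |\{d\colon x_1-d\in X,\ x_2-d\in X,\ w_1+d\in Y\}|
                           \le\rho:=\frac{2T^{12}\kap^2|X|}{N\lam}.
\end{equation}

Let $\Omega_3$ be the part of $\Omega_2$ on which \eqref{e:Ysig} and
\eqref{e:rigid} hold. We have shown that
\begin{equation}\label{e:lower}
  \PP(\Omega_3)\ge T^{-4}/2-3T^{-5}\ge T^{-5}.
\end{equation}

\subsection*{Counting the outcomes}
Condition on values of $x$, $y$, and $w$ for which $\Omega_3$ can occur. Then
$x+w$ is popular and \eqref{e:Ysig} holds. On $\Omega_3$ the element $y_2$
lies in $Y_\sig$. Once its value is fixed too, the whole outcome is determined
by $x_1$, because
  $$ x_2=x_1+y-y_2\qquad\text{and}\qquad w_1=x+w-x_1. $$
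Replacing $x_1$ by $x_1-d$ in these formulas turns $(x_1,x_2,w_1)$ into
$(x_1-d,x_2-d,w_1+d)$. Hence, by \eqref{e:rigid}, at most $\rho$ outcomes in
$\Omega_3$ have the given value of $y_2$. Each of them has conditional
probability at most $1/(M\mu)$. Consequently,
\begin{align*}
  \PP(\Omega_3)\le\frac{T^7\kap|Y|\,\rho}{M\mu}
   &=T^7\kap|Y|\cdot\frac{2T^{12}\kap^2|X|}{N\lam}
        \cdot\frac{T^2\kap t}{|X||Y|}\cdot2T^3\kap t\lam \\
   &=4T^{26}\kap^5t.
\end{align*}
By \eqref{e:contra} this is less than $4T^{-14}$, which contradicts
\eqref{e:lower}. The proof of Theorem~\ref{t:sum} is complete.

\end{document}
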